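\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath,enumerate}

\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\rr}{\mathfrak{r}}
\newcommand{\af}{\mathfrak{a}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\xx}{\mathbf{x}}
\newcommand{\FF}{\mathcal{T}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\rt}{\rightarrow}
\newcommand{\ov}{\overline}
\newcommand{\Ass}{\operatorname{Ass}}
\newcommand{\height}{\operatorname{height}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\injdim}{\operatorname{injdim}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Spec}{\operatorname{Spec}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
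\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{s}[theorem]{}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Injective resolutions over unramified regular rings]{Injective resolutions of local cohomology modules over locally unramified regular rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 13D45; Secondary 13D02, 13H05, 13N10}
\keywords{local cohomology, injective resolutions, Bass numbers, associated primes}

\begin{abstract}
Let $R$ be a regular ring which contains a field or, more generally, is locally unramified. Let $M=\FF(R)$ for a Lyubeznik functor $\FF$, for instance $M = H^i_I(R)$. We prove that if $c=\injdim M$ and $\mu_c(P,M)>0$, then $\dim R/P\leq 1$ and $\Spec(R/P)\rt\Spec(\Z)$ has finite fibres. In particular $P$ is maximal when $R$ is a Jacobson ring containing a field. We also prove that $M$ has finitely many associated primes and that its Bass numbers are uniformly bounded. The ring need not be excellent or of finite dimension. An example shows that the first result fails for ramified regular rings.
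\end{abstract}

\maketitle

\section{Introduction}
Apart from rings of differential operators, all rings in this paper are commutative and Noetherian. Regular rings may have infinite Krull dimension. For a prime $P$ of $R$ with residue field $k(P)$, the Bass number $\mu_i(P,M)=\dim_{k(P)}\Ext^i_{R_P}(k(P),M_P)$ counts the copies of the injective hull $E(R/P)$ in the $i^{th}$ term of a minimal injective resolution of $M$. We study these numbers for $M=\FF(R)$, where $R$ is regular and $\FF$ is a Lyubeznik functor (see \ref{functors}). The basic examples of such functors are $H^i_I(-)$ and their composites.

Suppose that $R$ contains a field. By work of Huneke and Sharp \cite{HuSh} and of Lyubeznik \cite{Lyu-1,Lyu-2}, the Bass numbers of $M$ are finite and $\injdim M\leq\dim\Supp M$. Puthenpurakal \cite{P} discovered that, over a polynomial ring in characteristic zero, only maximal ideals occur in the last term of the minimal injective resolution of $M$. Zhang \cite{Z} proved the same for all holonomic modules over such rings, and for $F$-finite $F$-modules over regular Jacobson rings of characteristic $p$. Islam \cite{I} extended Puthenpurakal's theorem to regular affine domains of characteristic zero. Switala and Zhang \cite{SZ} obtained the bound $\injdim M\geq\dim\Supp M-1$ for $F$-finite $F$-modules and for holonomic modules over power series rings; see also Dorreh \cite{Do} for regular local rings. These results do not cover general regular $\Q$-algebras or rings of mixed characteristic.

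A regular ring $R$ is \emph{locally unramified} if $R/pR$ is regular (possibly zero) for every prime number $p$. Every regular ring containing a field has this property, and so does every smooth $\Z$-algebra. The main result of the paper is the following.

\begin{theorem}\label{main}
Let $R$ be a locally unramified regular ring and let $\FF$ be a Lyubeznik functor on $Mod(R)$. Assume that $c=\injdim\FF(R)$ is finite, and let $P$ be a prime with $\mu_c(P,\FF(R))>0$.
\begin{enumerate}[\rm (1)]
\item $\dim R/P\leq 1$, and every fibre of $\Spec(R/P)\rt\Spec(\Z)$ is finite.
\item If $R/P$ contains a field then $V(P)$ is finite. If in addition $R$ is Jacobson then $P$ is maximal.
\end{enumerate}
Conversely, every prime $P$ with $V(P)$ finite occurs in this way for some $\FF$.
\end{theorem}

So a regular ring containing a field satisfies the conclusion of Puthenpurakal's theorem for all $\FF$ \emph{if and only if} it is Jacobson. Neither the field in (2) nor the hypothesis on ramification can be omitted; see Example \ref{det} and Proposition \ref{ramified}.

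Theorem \ref{main} is a consequence of a statement about all terms of the resolution. We put $\mu_i=0$ for $i<0$. Notice that a ring which is local, or which contains a field, is a $\Z_{(p)}$-algebra for some prime number $p$.

\begin{theorem}\label{generic}
Let $R$ be a locally unramified regular ring which is a $\Z_{(p)}$-algebra, and let $M=\FF(R)$ for a Lyubeznik functor $\FF$. For every prime $P$ there exists $g\in R\setminus P$ such that
\[
\mu_{i+\height(Q/P)}(Q,M)=\mu_i(P,M)
\]
for all $i\in\Z$ and all primes $Q\supseteq P$ with $g\notin Q$.
\end{theorem}

\begin{corollary}\label{injdim}
Let $R$ be a locally unramified regular ring and let $M=\FF(R)\neq0$. Then $\injdim M\geq\dim\Supp M-1$. If $R$ is Jacobson and contains a field then $\injdim M=\dim\Supp M$.
\end{corollary}

The same method controls the size of the resolution.

\begin{theorem}\label{finite}
Let $R$ be a locally unramified regular ring and let $\FF$ be a Lyubeznik functor on $Mod(R)$. Then
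\begin{enumerate}[\rm (1)]
\item $\Ass\FF(R)$ is finite. In particular $\Supp\FF(R)$ is closed.
\item There is an integer $b$ such that $\sum_i\mu_i(P,\FF(R))\leq b$ for all primes $P$ of $R$.
\end{enumerate}
\end{theorem}

Lyubeznik \cite[3.7]{Lyu-1} asked whether (1) holds for every regular ring. It is known in characteristic $p$ \cite{HuSh,Lyu-2}, for local and affine rings containing $\Q$ \cite{Lyu-1}, for unramified local rings \cite{Lyu-3}, and for $H^i_I(R)$ when $R$ is smooth over $\Z$ \cite{BBLSZ}. The closest earlier work is that of Murayama \cite{Mu}. For $R$ excellent and of finite dimension, he proves (1) when $\Q\subseteq R$, and he proves it for $H^i_I(R)$ when every $R/pR$ is regular and $F$-finite. (He also allows Dedekind base rings other than $\Z$, which we do not consider.) Theorem \ref{finite} removes the assumptions of excellence, finite dimension and $F$-finiteness. In particular it answers Lyubeznik's question for all regular rings containing a field. Ma \cite{Ma} has shown that both (1) and (2) fail for ramified regular local rings. For polynomial rings over an algebraically closed field of characteristic zero, a bound as in (2) at maximal ideals was given in \cite{P}, and bounds on certain families of primes were given in \cite{IP}.

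Like Murayama, we use Popescu's theorem to approximate $R$ by smooth algebras $S$. The maps $S\rt R$ are not flat, so they need not commute with $\FF$. Our main technical result, Theorem \ref{descent}, says that a holonomic module over $S$ becomes Tor-independent of $R$ after base change to a suitable larger smooth algebra.

The paper is arranged as follows. Section two collects background and introduces the $D$-modules that we use. Section three contains two lemmas, which are applied in section four to prove Theorem \ref{descent}. Theorems \ref{main} and \ref{generic} and Corollary \ref{injdim} are proved in section five, and Theorem \ref{finite} in section six. The last section gives the two examples.

\section{Preliminaries}
For a homomorphism $S\rt R$ and a prime $P$ of $R$ we write $P\cap S$ for the contraction. The unit ideal has height $\infty$.

\begin{s}\label{functors}\textit{Lyubeznik functors:}
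Let $Y$ be locally closed in $\Spec(R)$ and let $Y'$ be closed in $Y$. There is a long exact sequence of functors
\begin{equation}\label{les}
\cdots\rt H^i_{Y'}(-)\rt H^i_Y(-)\rt H^i_{Y\setminus Y'}(-)\rt H^{i+1}_{Y'}(-)\rt\cdots.
\end{equation}
Call a functor \emph{basic} if it is the kernel of an arrow in such a sequence. By exactness, images and cokernels of the arrows are basic. So is $H^i_Y(-)$, as one sees by taking $Y'=Y$. A \emph{Lyubeznik functor} is a finite composite of basic functors.

Choose $f_1,\ldots,f_{r_3}\in R$ and $r_1\leq r_2\leq r_3$ such that the sets $Z_l=V(f_1,\ldots,f_{r_l})$ satisfy $Y=Z_1\setminus Z_3$ and $Y'=Z_2\setminus Z_3$. Let $C_l=\bigotimes_{i\leq r_l}(R\rt R_{f_i})$ be the \v{C}ech complex. The kernels of the projections $C_3\rt C_2$, $C_3\rt C_1$ and $C_2\rt C_1$, shifted by one, form a termwise split exact sequence of bounded complexes
\begin{equation}\label{cech}
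0\rt C'\rt C\rt C''\rt0.
\end{equation}
Tensoring with a module and taking cohomology gives \eqref{les}. The same complexes define a Lyubeznik functor over any $R$-algebra, which we denote by the same letter. It follows that Lyubeznik functors commute with flat base change.
\end{s}

\begin{s}\textit{Bass numbers and Betti numbers:}
Put $\beta_j(P,M)=\dim_{k(P)}\Tor_j^R(M,k(P))$. If $R$ is regular then $k(P)$ is resolved over $R_P$ by a Koszul complex. Its self-duality gives, for every module $M$,
\begin{equation}\label{bass}
\mu_i(P,M)=\beta_{\height P-i}(P,M).
\end{equation}
\end{s}

\begin{s}\label{serre}\textit{Heights:}
We need the following known form of Serre's intersection theorem. \emph{If $B\rt C$ is a local homomorphism and $B$ is regular, then $\height\af C\leq\height\af$ for every ideal $\af$ of $B$.}

To see this we may assume that $\af$ is prime. After localizing and completing we may assume that $C$ is complete and that $\af C$ is primary to its maximal ideal. By \cite[1.1]{AFH}, $C$ is a quotient of a regular local ring $B'$ which is flat and local over $B$. By \cite[V.B.6]{Se} we have $\dim C+\dim B'/\af B'\leq\dim B'$. Thus $\dim C\leq\height\af B'=\height\af$.
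\end{s}

\begin{s}\label{popescu}\textit{Smooth algebras:}
From now on $A$ is one of the rings $\Q$, $\F_p$, $\Z_{(p)}$. A reader interested only in $\Q$-algebras may take $A=\Q$ throughout.

Let $R$ be a locally unramified regular ring which is a flat $A$-algebra. As prime fields are perfect, the fibres of $A\rt R$ are geometrically regular. Popescu's theorem \cite{Po} then says that every homomorphism from a finitely generated $A$-algebra to $R$ factors through a smooth $A$-algebra.

Given $S\rt R$ with $S$ smooth over $A$, an \emph{enlargement} of $S$ is a factorization $S\rt S'\rt R$ with $S'$ smooth over $A$. Any finite set of elements of $R$, together with the polynomial relations over $S$ that they satisfy, lifts to an enlargement. Indeed we can apply Popescu's theorem to the $S$-subalgebra that these elements generate.
\end{s}

\begin{s}\label{dmod}\textit{$D$-modules:}
Let $S$ be a smooth $A$-algebra or a localization of one. Let $D_S$ be Grothendieck's ring of $A$-linear differential operators on $S$. It is projective as a left $S$-module. Its formation commutes with localization and with reduction modulo $p$. We use two standard facts; see \cite[\S2]{BO}, where $D$-modules appear as modules with a stratification.
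\begin{enumerate}[\rm (a)]
\item Let $S\rt S'$ be a homomorphism, where $S'$ is a ring of the same kind over $A$ or over a residue field of $A$. If $N$ is a $D_S$-module then $N\otimes_SS'$ is a $D_{S'}$-module, functorially in $N$ and compatibly with composition of ring maps. Using a $D_S$-free resolution of $N$, each $\Tor^S_j(N,S')$ becomes a $D_{S'}$-module.
\item If $A$ is a field and $S$ is local, then a $D_S$-module which is finitely generated over $S$ is free over $S$. (Its Fitting ideals are $D_S$-stable, and $S$ is a simple $D_S$-module.)
\end{enumerate}
\end{s}

\begin{s}\label{fmod}\textit{$F$-modules:}
Let $S$ be smooth over $\F_p$, or a power series ring over a perfect field of characteristic $p$. Let $F^*$ be base change along the Frobenius map; it is exact. An $F$-module is a module $M$ with an isomorphism $\theta\colon M\rt F^*M$. It is \emph{$F$-finite, generated by $G$}, if it is the limit of the system $G\rt F^*G\rt F^{2*}G\rt\cdots$ induced by a map $G\rt F^*G$ with $G$ finitely generated. We need the following results.
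\begin{enumerate}[\rm (a)]
\item $F$-finite $F$-modules are closed under $F$-submodules, $F$-quotients and $M\mapsto M_f$. The map $G\rt F^*G$ can be chosen injective \cite[\S2]{Lyu-2}.
\item An $F$-module has a $D_S$-module structure for which $\theta$ is $D_S$-linear. This structure is unique, since an operator of order less than $p^e$ acts on $F^{e*}M=S\otimes_SM$ through the first factor. An $F$-finite $F$-module has finite length over $D_S$ \cite[\S5]{Lyu-2}.
\item $F^*$ is an autoequivalence of the category of $D_S$-modules \cite[\S2]{AMBL}.
\item If $M$ is $F$-finite and generated by $G$, then the image of $G$ generates $M$ over $D_S$ \cite[4.4]{AMBL}.
\end{enumerate}
\end{s}

We now fix a class of $D$-modules over each base. The third case is modelled on \cite{Lyu-3,NB}.

\begin{definition}
Let $S$ be smooth over $A$. Define $\HH(S)$ to be the class of $D_S$-modules $N$ such that
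\begin{itemize}
\item for $A=\Q$: $N$ is holonomic;
\item for $A=\F_p$: $N$ has finite length, and each composition factor is a $D_S$-module direct summand of an $F$-finite $F$-module;
\item for $A=\Z_{(p)}$: $N[1/p]\in\HH(S[1/p])$, and both $N/pN$ and $(0:_Np)$ lie in $\HH(S/pS)$.
\end{itemize}
\end{definition}

When $A$ is a field, $\HH(S)$ is closed under submodules, quotients and extensions. A function on a spectrum is \emph{constructible} if it takes finitely many values, each on a constructible set.

\begin{proposition}\label{class}
Let $S$ be smooth over $A$ and let $N\in\HH(S)$.
\begin{enumerate}[\rm (1)]
\item $\HH(S)$ contains $S$ and $N_f$ for every $f\in S$. It is closed under finite direct sums, and under kernels and cokernels of $D_S$-linear maps.
\item If $S'$ is an $S$-algebra which is smooth over $A$ or over a residue field of $A$, then $\Tor_j^S(N,S')\in\HH(S')$ for all $j$.
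\item The function $\beta_j(-,N)$ on $\Spec(S)$ is finite-valued and constructible. It is zero for $j>\dim S$.
\end{enumerate}
\end{proposition}
\begin{proof}
We first prove (1) and (2). When $A$ is a field we also prove
\begin{enumerate}
\item[$(*)$] if $S$ is a domain then $N_g$ is finitely generated over $S_g$ for some $g\neq0$.
\end{enumerate}

\textit{Case 1:} $A=\Q$. Holonomicity is preserved by localization at an element and by derived inverse images, and holonomic modules are generically coherent; see \cite[\S\S3.1--3.2]{HTT}. These assertions descend from $\mathbb{C}$ to $\Q$ by faithful flatness.

\textit{Case 2:} $A=\F_p$. Let $M$ be an $F$-finite $F$-module. By \ref{fmod}(c), $\theta$ maps the $D_S$-socle of $M$ onto $F^*$ of this socle. So the socle is an $F$-submodule. By \ref{fmod}(a),(b) the socle filtration of $M$ is finite, and its layers are $F$-finite and semisimple over $D_S$. Hence $M\in\HH(S)$.

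The assertions about $N_f$ and $\Tor$, as well as $(*)$, pass to direct summands and extensions. So it is enough to check them for $M$. The module $M_f$ is $F$-finite. Let $M$ be generated by an injection $G\rt F^*G$. Frobenius is flat on both $S$ and $S'$, so there are natural isomorphisms
\[
\Tor_j^S(F^*(-),S')\cong F^*\Tor_j^S(-,S').
\]
On $D_S$-modules they are $D_{S'}$-linear by \ref{dmod}(a). Thus $\Tor_j^S(M,S')$ is an $F$-finite $F$-module generated by $\Tor_j^S(G,S')$, and its two $D_{S'}$-structures agree by \ref{fmod}(b). This proves (2). If $S$ is a domain then $G$ and $F^*G$ have the same rank. So $G\rt F^*G$ becomes bijective after inverting some $g\neq0$, and then $M_g=G_g$.

\textit{Case 3:} $A=\Z_{(p)}$. Let $L$ be the image of a map $N_1\rt N_2$ in $\HH(S)$. Then $L/pL$ is a quotient of $N_1/pN_1$, and $(0:_Lp)\subseteq(0:_{N_2}p)$. Hence $L\in\HH(S)$. By the snake lemma for multiplication by $p$, if two terms of a short exact sequence lie in $\HH(S)$ then so does the third. This gives kernels and cokernels, and the rest of (1) is immediate.

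If $S'$ is smooth over $\Q$ then (2) follows from Case 1. Let $S'$ be smooth over $\F_p$, and put $\ov S=S/pS$. The reduction modulo $p$ of a $D_S$-free resolution of $N$ has homology $N/pN$ in degree zero and $(0:_Np)$ in degree one. So we have exact sequences of $D_{S'}$-modules
\[
\Tor_{j-1}^{\ov S}((0:_Np),S')\rt\Tor_j^S(N,S')\rt\Tor_j^{\ov S}(N/pN,S'),
\]
and Case 2 applies. Finally let $S'$ be smooth over $A$ and put $L_j=\Tor_j^S(N,S')$. Then $L_j[1/p]$ is holonomic, and the exact sequences
\[
0\rt L_j/pL_j\rt\Tor_j^S(N,S'/pS')\rt(0:_{L_{j-1}}p)\rt0
\]
show that $L_j\in\HH(S')$.

It remains to prove (3). The vanishing for $j>\dim S$ holds because $S$ is regular. Given a prime $\q$, choose $g\notin\q$ such that $S'=(S/\q)_g$ is smooth over its prime field. By (2) and $(*)$ we may change $g$ so that every $\Tor_j^S(N,S')$ is free of finite rank. Then $\beta_j(-,N)$ is equal to this rank on all of $\Spec(S')$. Noetherian induction completes the proof.
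\end{proof}

\section{Two lemmas}
Let $S$ be smooth over $A$, let $N$ be an $S$-module and let $B$ be an $S$-algebra. We say that $N$ is \emph{transversal to $B$} if $\Tor_j^S(N,B)=0$ for all $j>0$. Put
\[
X_j(N,B)=\{Q\in\Spec(B)\mid\Tor_j^S(N,k(Q))\neq0\}.
\]
This set is the inverse image of $X_j(N,S)$. It is empty for $j>\dim S$, and it is constructible if $N\in\HH(S)$. The first lemma is a variant of the usual acyclicity criteria.

\begin{lemma}\label{lemma1}
Assume that $B$ is regular. Then $N$ is transversal to $B$ if and only if $\height Q\geq j$ for all $j$ and all $Q\in X_j(N,B)$.
\end{lemma}
\begin{proof}
Put $W_b=\Tor_b^S(N,B)$. For a prime $Q$ of height $h$ there is a spectral sequence
\[
E^2_{a,b}=\Tor_a^B(W_b,k(Q))\Longrightarrow\Tor_{a+b}^S(N,k(Q)),
\]
with $E^2_{a,b}=0$ for $a>h$. This shows that the condition is necessary. Suppose that $N$ is not transversal. Let $b>0$ be maximal with $W_b\neq0$, and take $Q\in\Ass_BW_b$. By \eqref{bass} the corner term $E^2_{h,b}$ is non-zero. Hence $Q\in X_{h+b}(N,B)$, although $\height Q<h+b$.
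\end{proof}

The first part of the next proof is the familiar argument behind Kashiwara's lemma.

\begin{lemma}\label{lemma2}
Let $B$ be the localization of a smooth $A$-algebra at a prime. Let $\xx=x_1,\ldots,x_n$ be part of a regular system of parameters of $B$. If $B$ has mixed characteristic, assume that $n\geq1$ and $x_n=p$. Let $W$ be an $(\xx)$-torsion $D_B$-module such that $(0:_W\xx)$ is finitely generated over $B$. Then all the Koszul homology modules $H_a(\xx;W)$ are finitely generated over $B$.
\end{lemma}
\begin{proof}
We use induction on $n$. There is nothing to prove for $n=0$.

Suppose first that $B$ contains a field or that $n\geq2$, and put $t=x_1$. Then $B/tB$ is again a localization of a smooth $A$-algebra, so $t$ belongs to a system of \'etale coordinates. The divided powers of $\partial=\partial/\partial t$ satisfy
\[
\partial^{[m]}\circ t^m=\sum_{i=0}^m\binom{m}{i}t^i\partial^{[i]}\in1+tD_B.
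\]
So $t^mw=0$ implies $w\in tW$. Thus $t$ is surjective on $W$, and
\[
H_a(\xx;W)\cong H_{a-1}(x_2,\ldots,x_n;(0:_Wt)).
\]
As $(0:_Wt)=\Tor_1^B(W,B/tB)$ is a $D_{B/tB}$-module, the induction hypothesis applies.

We are left with the case where $\xx$ consists of $p$ alone. We must show that $W/pW$ is finitely generated. The modules $V_i=(0:_Wp)\cap p^iW$ form a descending chain of $D_{B/pB}$-modules, all finitely generated over $B/pB$. By \ref{dmod}(b) the quotients $V_i/V_{i+1}$ are free. Counting ranks, we find $r$ with $V_i=V_{i+1}$ for all $i\geq r$.

Suppose $p^{i+1}w=0$ with $i\geq r$. Then $p^iw\in V_i=V_{i+1}$, so $p^i(w-pw')=0$ for some $w'\in W$. Repeating this gives $W=(0:_Wp^r)+pW$. Finally $(0:_Wp^r)$ is finitely generated, since it has a finite filtration whose factors embed in $(0:_Wp)$.
\end{proof}

\section{Descent to a smooth algebra}
In this section $R$ is a locally unramified regular ring which is a flat $A$-algebra.

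\begin{theorem}\label{descent}
Let $S\rt R$ be a homomorphism with $S$ smooth over $A$, and let $N\in\HH(S)$. Then there is an enlargement $S'$ of $S$ such that the $S'$-module $N\otimes_SS'$ is transversal to $R$.
\end{theorem}
\begin{proof}
Let $Z(N)$ be the set of primes $Q$ of $R$ such that $N$ is not transversal to $R_Q$. For $0\leq j\leq\dim S$ let $J_j\subseteq R$ be the radical ideal defining the closure of $X_j(N,R)$. This set is constructible, so it contains the minimal primes of $J_j$. Lemma \ref{lemma1} therefore gives
\begin{equation}\label{good}
Q\notin Z(N)\quad\Longleftrightarrow\quad\height J_jR_Q\geq j\ \text{ for all }j.
\end{equation}
Thus $Z(N)$ is the union, over all $j$, of the components of $V(J_j)$ of height less than $j$. In particular it is closed.

Suppose that $Z(N)$ is non-empty and let $P$ be minimal in it. We will find an enlargement $S'$ such that $N'=N\otimes_SS'$ satisfies
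\[
Z(N')\subseteq Z(N)\setminus\{P\}.
\]
Since $N'\in\HH(S')$ by \ref{class}(2), the theorem then follows by Noetherian induction.

Put $n=\height P$ and $\p=P\cap S$. Choose $\xx=x_1,\ldots,x_n$ in $P$ forming a regular system of parameters of $R_P$, with $x_n=p$ if $R_P$ has mixed characteristic. A minimal prime of $J_j$ strictly contained in $P$ is not in $Z(N)$, so its height is at least $j$. Consequently
\begin{equation}\label{atP}
\height J_jR_P\geq j\ \text{ for }j\leq n,\qquad\text{and}\qquad(\xx)\subseteq\sqrt{J_jR_P}\ \text{ for }j>n.
\end{equation}

\textit{Step 1: The choice of $S'$.}
There is an enlargement $S'$, with lifts of the $x_i$ (denoted by the same letters, $p$ being lifted to $p$) and ideals $J_j'$ satisfying $J_j'R=J_j$, such that the following hold for $B=S'_{P\cap S'}$:
\begin{enumerate}[\rm (a)]
\item $X_j(N,S')\subseteq V(J_j')$ for all $j$;
\item $\p B\subseteq\xx B$;
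\item $\xx B\subseteq\sqrt{J_j'B}$ for $j>n$.
\end{enumerate}
Indeed, fix finite generating sets of $\p$ and of the $J_j$. Write $X_j(N,S)$ as a finite union of sets $V(\af)\setminus V(g)$. For each such set and each generator $y$ of $J_j$, some power of $gy$ lies in $\af R$. Also there exist $u\in R\setminus P$ and $m\geq1$ with $u\p R\subseteq\xx R$ and $ux_i^m\in J_j$ for all $i$ and all $j>n$. These memberships are expressed by finitely many equations over $S$ among finitely many elements of $R$. Lift them by \ref{popescu}, and let $J_j'$ be generated by the lifts of the generators of $J_j$. Then (a), (b) and (c) hold.

\textit{Step 2: $Z(N')\subseteq Z(N)$.}
Let $Q\notin Z(N)$ and put $\q=Q\cap S'$. By \ref{serre} and \eqref{good},
\[
\height J_j'S'_\q\geq\height J_jR_Q\geq j\quad\text{for all }j.
\]
By (a) and Lemma \ref{lemma1}, $N$ is transversal to $S'_\q$. Hence $\Tor_j^{S'}(N',R_Q)\cong\Tor_j^S(N,R_Q)$, which is zero for $j>0$.

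\textit{Step 3: The $D_B$-module $W_b=\Tor_b^S(N,B)$ is $(\xx)$-torsion for $b>0$.}
Let $\q\in X_j(N,B)$ be a prime which does not contain $\xx B$. It contains $J_j'B$ by (a), so $j\leq n$ by (c). Now \ref{serre} and \eqref{atP} give
\[
\height\q\geq\height J_j'B\geq\height J_jR_P\geq j.
\]
By Lemma \ref{lemma1}, $N$ is transversal to each $B_{x_i}$, as required.

\textit{Step 4: The modules $H_a(\xx;W_0)$ are finitely generated over $B$.}
The $x_i$ are linearly independent in $PR_P/P^2R_P$. So they are part of a regular system of parameters of $B$, and $\ov B=B/\xx B$ is a localization of a smooth algebra over a prime field. By (b) the map $S\rt\ov B$ factors through $k(\p)$. Hence
\[
\Tor_j^S(N,\ov B)\cong\Tor_j^S(N,k(\p))\otimes_{k(\p)}\ov B,
\]
which is finitely generated by \ref{class}(3). Consider the spectral sequence
\[
E^2_{a,b}=H_a(\xx;W_b)=\Tor_a^B(W_b,\ov B)\Longrightarrow\Tor_{a+b}^S(N,\ov B).
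\]
It is concentrated in $0\leq a\leq n$ and $0\leq b\leq\dim S$. We show by descending induction on $b$ that all terms in row $b$ are finitely generated.

Assume this for the rows above row $b$. If $a=n$ or $b=0$, no non-zero differential enters position $(a,b)$. The differentials leaving it land in subquotients of higher rows, and $E^\infty_{a,b}$ is finitely generated. So $E^2_{a,b}$ is finitely generated in these cases. This settles $b=0$. For $b>0$ it shows that $E^2_{n,b}=(0:_{W_b}\xx)$ is finitely generated, and then Step 3 and Lemma \ref{lemma2} give the rest of the row.

\textit{Step 5: $P\notin Z(N')$.}
We have $\Tor_a^{S'}(N',\ov B)=H_a(\xx;W_0)$. These are $D_{\ov B}$-modules, so by Step 4 and \ref{dmod}(b) they are free over $\ov B$. The map $S'\rt k(P)$ factors through $\ov B$. It follows that
\[
\Tor_a^{S'}(N',k(P))\cong H_a(\xx;W_0)\otimes_{\ov B}k(P),
\]
and this vanishes for $a>n=\height P$. A prime $Q\subsetneq P$ is not in $Z(N')$ by Step 2, so $\Tor_a^{S'}(N',k(Q))=0$ for $a>\height Q$. By Lemma \ref{lemma1}, $N'$ is transversal to $R_P$.
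\end{proof}

\begin{corollary}\label{model}
Let $\FF$ be a Lyubeznik functor on $Mod(R)$. There exist a smooth $A$-algebra $S$, a homomorphism $S\rt R$ and a module $N\in\HH(S)$ transversal to $R$ such that $\FF(R)\cong N\otimes_SR$.
\end{corollary}
\begin{proof}
The module $R$ has such a description, with $N=S=A$. Suppose that $M=N\otimes_SR$ has one and that $\GG$ is a basic functor. It suffices to find one for $\GG(M)$.

Enlarge $S$ so that the elements $f_i$ in \ref{functors} lift to $S$, and replace $N$ by its base change. Form \eqref{cech} over $S$ and tensor with $N$. We get a termwise split exact sequence $0\rt L'\rt L\rt L''\rt0$ of bounded complexes in $\HH(S)$. Its base change to $R$ computes \eqref{les} for $M$. Apply Theorem \ref{descent} to the direct sum of all the terms of these three complexes and all the cokernels of their differentials. As cokernels commute with base change, we may assume that all these modules are transversal to $R$.

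The kernel of a surjection between transversal modules is transversal, and it commutes with $-\otimes_SR$. Let $B^i\subseteq L^i$ be the module of coboundaries. Applying this observation to $L^i\rt L^i/B^i$ and then to $L^i/B^i\rt B^{i+1}$, we see that $H^i(L)$ is transversal and that the natural map $H^i(L)\otimes_SR\rt H^i(L\otimes_SR)$ is bijective. The same holds for $L'$ and $L''$.

So the cohomology sequence over $S$ is a bounded exact sequence of transversal modules in $\HH(S)$, and its base change is \eqref{les} for $M$. Working from the right, the kernel of each arrow is transversal and commutes with $-\otimes_SR$. One of these kernels is the module that we want.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{generic}}
We first transfer Proposition \ref{class}(3) to $R$.

\begin{proposition}\label{constructible}
Let $R$ be a locally unramified regular ring which is a $\Z_{(p)}$-algebra, and let $M=\FF(R)$. The functions $\beta_j(-,M)$ on $\Spec(R)$ are finite-valued and constructible, and all but finitely many of them are zero. Moreover $\Ass M$ is finite.
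\end{proposition}
\begin{proof}
A regular ring is a finite product of domains, so we may assume that $R$ is a domain. Then it is a flat algebra over one of $\Q$, $\F_p$, $\Z_{(p)}$. Take $S$ and $N$ as in Corollary \ref{model}. By transversality $\Tor_j^R(M,k(Q))\cong\Tor_j^S(N,k(Q))$, and so $\beta_j(Q,M)=\beta_j(Q\cap S,N)$. The first assertion now follows from \ref{class}(3).

The set $X_j(N,R)$ is constructible and consists of primes of height at least $j$. So its members of height exactly $j$ are generic points of its closure, and there are finitely many of them. By \eqref{bass} every associated prime of $M$ is such a member for some $j\leq\dim S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{generic}]
By Proposition \ref{constructible} there is $g\notin P$ such that every $\beta_j(-,M)$ is constant on $V(P)\setminus V(g)$. Since $\height Q=\height P+\height(Q/P)$, the result follows from \eqref{bass}.
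\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(1) Let $p$ be a prime number such that $B=(R/P)\otimes\Z_{(p)}$ is non-zero. Apply Theorem \ref{generic} to $R\otimes\Z_{(p)}$. We have $\mu_c(P,\FF(R))>0$, while all Bass numbers of index greater than $c$ vanish. Hence there is a non-zero $g\in B$ which lies in every non-zero prime of $B$. The height one primes of $B$ are then minimal over $g$, so they are finite in number. A prime of height two would contain infinitely many of them. Thus $\Spec(B)$ is finite and $\dim B\leq1$.

Every fibre of $\Spec(R/P)\rt\Spec(\Z)$ lies in $\Spec(B)$ for some $p$, and so does every chain of primes of $R/P$. This proves (1).

(2) There is only one non-empty fibre, so $V(P)$ is finite. If $R$ is Jacobson then $P$ is a finite intersection of maximal ideals, and hence is maximal.

For the converse let $V(P)$ be finite. Choose $g\notin P$ which lies in all the other primes of $V(P)$. Then $Y=\{P\}=V(P)\setminus V(g)$ is locally closed and $PR_g$ is maximal. So $H^{\height P}_Y(R)=H^{\height P}_{PR_g}(R_g)=E(R/P)$. This module has injective dimension zero and $\mu_0(P,E(R/P))=1$.
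\end{proof}

If $R$ is not Jacobson, there are a non-maximal prime $P$ and an element $g$ such that $(R/P)_g$ is a field. Then $V(P)$ is finite, by the argument in (1). This justifies the characterization of Jacobson rings stated after Theorem \ref{main}.

\begin{proof}[Proof of Corollary \ref{injdim}]
Let $P$ be minimal in $\Supp M$, so that $\mu_0(P,M)>0$. Let $\m\supseteq P$ be a maximal ideal and put $e=\height(\m/P)$. The supremum of these numbers $e$ is $\dim\Supp M$, and we may assume $e\geq1$. Recall that in a local domain of dimension $e$ the primes of height $e-1$ have zero intersection. So for any $g\notin P$ there is a prime $Q$ with $P\subseteq Q\subsetneq\m$, $g\notin Q$ and $\height(Q/P)=e-1$. Taking $g$ from Theorem \ref{generic} for $R_\m$, we get $\mu_{e-1}(Q,M)>0$. This proves the inequality.

If $R$ is Jacobson and contains a field, take $g$ from Theorem \ref{generic} for $R$ itself. There is a maximal ideal $\n\supsetneq Q$ with $g\notin\n$. Then $i=\height(\n/P)\geq e$ and $\mu_i(\n,M)>0$. So $\injdim M\geq\dim\Supp M$. The opposite inequality is \cite[3.4(b)]{Lyu-1} and \cite[1.4]{Lyu-2}.
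\end{proof}

\section{Proof of Theorem \ref{finite}}
Proposition \ref{constructible} handles any finite set of residue characteristics. For the others we adapt to Lyubeznik functors the argument of Bhatt, Blickle, Lyubeznik, Singh and Zhang \cite{BBLSZ}. Until the final proof, $R$ is a locally unramified regular domain of characteristic zero. ``Almost all $p$'' means all but finitely many prime numbers $p$.

\begin{s}\label{koszul}
In \ref{functors} replace each complex $R\rt R_{f_i}$ by $R\xrightarrow{f_i^t}R$. This replaces \v{C}ech complexes by Koszul complexes, and turns a basic functor $\GG$ into a functor $\GG^{(t)}$. Composing, we get a functor $\FF^{(t)}$ for each Lyubeznik functor $\FF$ (with a fixed presentation). These functors preserve finite generation and commute with flat base change and direct limits. The usual maps between Koszul complexes give $\FF=\varinjlim_t\FF^{(t)}$.

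If $\ov R$ is a regular $R$-algebra of characteristic $p$, then $F^*\FF^{(t)}(\ov R)=\FF^{(pt)}(\ov R)$, compatibly with the transition maps. Hence
\begin{equation}\label{limit}
\FF(\ov R)=\varinjlim_eF^{e*}\FF^{(1)}(\ov R).
\end{equation}
\end{s}

\begin{s}\label{modp}
Let $\GG$ be a basic functor or one of its Koszul versions. Suppose that $p$ is a non-zerodivisor on a module $M$, and on all terms of the long exact sequence which defines $\GG(M)$. Then the reduction of this sequence modulo $p$ is the corresponding sequence for $M/pM$. The images and cokernels of its arrows embed in its terms, so they have no $p$-torsion. Therefore $p$ is a non-zerodivisor on $\GG(M)$, and the natural map $\GG(M)/p\GG(M)\rt\GG(M/pM)$ is bijective.
\end{s}

\begin{lemma}\label{almost}
Put $M=\FF(R)$ and $G=\FF^{(1)}(R)$. For almost all $p$ the following hold.
\begin{enumerate}[\rm (1)]
\item $p$ is a non-zerodivisor on $G$, and $G/pG\rt\FF^{(1)}(R/pR)$ is bijective.
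\item $M\rt\FF(R/pR)$ is surjective.
\item $p$ is a non-zerodivisor on $M$, and $M/pM\rt\FF(R/pR)$ is bijective.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) A finitely generated $R$-module has no $p$-torsion for almost all $p$. Apply \ref{modp} to each factor of $\FF^{(1)}$ in turn.

(2) Let $p$ satisfy (1). It is enough to prove surjectivity at each prime $P$ containing $p$. By Cohen's structure theorem there is a faithfully flat map $R_P\rt R'=V[[X_1,\ldots,X_m]]$, where $V$ is the ring of Witt vectors of a perfect field $k$. Put $\ov R=R'/pR'$. The ring $D$ of $V$-linear differential operators on $R'$ maps onto the ring of differential operators on $\ov R=k[[X_1,\ldots,X_m]]$. The map $\FF(R')\rt\FF(\ov R)$ is $D$-linear by the description in \ref{functors}. By (1) its image contains the image of $\FF^{(1)}(\ov R)$.

By \eqref{limit}, $\FF(\ov R)$ is an $F$-finite $F$-module generated by $\FF^{(1)}(\ov R)$. Its structure map is the base change isomorphism for Frobenius, which is $D$-linear. So by \ref{fmod}(b),(d) the image of $\FF^{(1)}(\ov R)$ generates $\FF(\ov R)$ over $D$. This proves (2).

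(3) We use induction on the number of basic factors. Let $\FF=\GG\circ\FF'$ with $\GG$ basic, and assume (3) for $M'=\FF'(R)$. Let $Y_0$ be one of the three sets $Y'$, $Y$, $Y\setminus Y'$ which define $\GG$. Apply (2) to the finitely many non-zero functors $H^i_{Y_0}\circ\FF'$. For almost all $p$ we find that $H^i_{Y_0}(M')\rt H^i_{Y_0}(M'/pM')$ is surjective for all $i$. Then $p$ is a non-zerodivisor on every $H^i_{Y_0}(M')$, and \ref{modp} gives (3) for $\FF$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}]
We may assume that $R$ is a domain. By \eqref{bass}, part (2) asks for a bound on $\sum_j\beta_j(P,M)$, where $M=\FF(R)$. If $R$ has positive characteristic then both parts follow from Proposition \ref{constructible}.

Otherwise choose a finite non-empty set $\Sigma$ of prime numbers outside which Lemma \ref{almost} holds. Apply Proposition \ref{constructible} to $R\otimes\Z_{(p)}$ for $p\in\Sigma$. This proves both assertions for primes whose residue characteristic is in $\Sigma\cup\{0\}$.

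Now let $P$ contain a prime number $p\notin\Sigma$. By \ref{almost}(3), $P\notin\Ass M$. Put $\ov R=R/pR$. The functor $F^*$ takes minimal free resolutions over $\ov R_P$ to minimal free resolutions, so it preserves the Betti numbers of finitely generated modules. Thus \eqref{limit} and Lemma \ref{almost} give
\[
\beta_j^R(P,M)=\beta_j^{\ov R}(P\ov R,M/pM)\leq\beta_j^{\ov R}(P\ov R,G/pG)=\beta_j^R(P,G).
\]
The module $G$ is finitely generated and does not depend on $p$. Since $R$ is regular, $\Spec(R)$ is covered by finitely many basic open sets on each of which $G$ has a finite free resolution. So $\sum_j\beta_j^R(P,G)$ is bounded.
\end{proof}

\section{Two examples}
The first example shows that the Jacobson property alone does not force $P$ to be maximal in Theorem \ref{main}.

\begin{example}\label{det}
Let $X$ be a $2\times3$ matrix of variables, let $R=\Z[X]$, and let $I$ be the ideal of $2\times2$ minors. Let $P$ be generated by the entries of $X$. Lyubeznik, Singh and Walther \cite{LSW} proved that $H^3_I(R)\cong H^6_P(\Q[X])$. This is $E(R/P)$. So $c=0$ and $\mu_c(P,H^3_I(R))=1$, while $R/P=\Z$.
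\end{example}

The second example shows that Theorem \ref{main} is false for ramified regular rings. It combines the idea of Ma's construction \cite{Ma} with the Brenner--Monsky example from tight closure theory. We state the two results that we need.

\begin{s}\label{reisner}
Let $\rr\subseteq\Z_{(2)}[w]=\Z_{(2)}[w_1,\ldots,w_6]$ be the Stanley--Reisner ideal of the six-vertex triangulation of the real projective plane. Then $E=H^4_\rr(\Z_{(2)}[w])$ is non-zero and is killed by $2$, and $H^i_\rr(-)=0$ for $i>4$. See \cite[\S4]{DSZ}. (The modules are graded, so this may be checked over $\Z_2[[w]]$.)
\end{s}

\begin{s}\label{bm}
Put
\[
g_1=z^4+xyz^2+x^3z+y^3z+tx^2y^2,\qquad g_2=s_1x^4+s_2y^4+s_3z^4+y^3z^3.
\]
Let $k$ be an algebraically closed field of characteristic two, and specialize $t$ to $\alpha\in k\setminus\{0\}$. Then $k[x,y,z]/(g_1)$ is a normal graded domain with parameters $x,y$. Brenner and Monsky \cite{BM} proved that $y^3z^3$ lies in the tight closure of $(x^4,y^4,z^4)$ in this ring if $\alpha$ is transcendental over $\F_2$, and that it does not if $\alpha$ is algebraic. By Hochster's description of tight closure as solid closure \cite{Ho} (see also \cite[\S1]{Br}), this membership is equivalent to
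\[
H^2_{(x,y)}\big(k[x,y,z,s_1,s_2,s_3]/(g_1,g_2)\big)\neq0.
\]
\end{s}

\begin{proposition}\label{ramified}
There are a regular ring $R$ of finite type over $\Z_{(2)}$ and an ideal $J$ such that $M=H^{12}_J(R)$ is non-zero and has the following property. If $\mu_i(P,M)>0$ for some $i$, then $2\in P$ and $V(P)$ is infinite.
\end{proposition}
\begin{proof}
Put $\Lambda=\F_2[t,t^{-1}]$, $K=\F_2(t)$ and $U=\Lambda[x,y,z,s_1,s_2,s_3]$. For $m\geq1$ let $N_m=H^2_{(x,y)}(U/(g_1^m,g_2^m))$. Let $\n$ be a maximal ideal of $\Lambda$. The ring $U/(\n,g_1^m,g_2^m)$ has a finite filtration by quotients of $U/(\n,g_1,g_2)$, and $H^2_{(x,y)}(-)$ is right exact. So \ref{bm} gives $N_m=\n N_m$. Thus $N_m$ is a divisible $\Lambda$-module. Also $N_1\otimes_\Lambda K\neq0$ by \ref{bm}. The tensor product of a torsion module and a divisible module is zero. Hence $N_m\otimes_\Lambda N_m$ is a $K$-vector space, and it is non-zero for $m=1$.

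Let $V=U\otimes_\Lambda U$. Write $x',y',g_3,g_4$ for the copies of $x,y,g_1,g_2$ in the second factor, and put $H=H^4_{(x,y,x',y')}(V)$. Then
\[
H\otimes_VV/(g_1^m,\ldots,g_4^m)\cong N_m\otimes_\Lambda N_m.
\]
By passing to direct limits, $H\otimes_VW$ is a $K$-vector space for every $(g_1,\ldots,g_4)$-torsion $V$-module $W$.

Take new variables $a=a_1,\ldots,a_4$. Put $f=\sum a_ig_i$ and $W=H^4_{(a)}(V[a]/(f))$. After inverting any $g_i$ we can use $f$ as one of the four variables, so $W_{g_i}=0$. Thus $W$ is $(g_1,\ldots,g_4)$-torsion. Its graded component of degree $-4$ is $V/(g_1,\ldots,g_4)$. Hence $H\otimes_VW$ is a non-zero $K$-vector space.

Let $\widetilde V$ be the polynomial ring over $\Z_{(2)}[t,t^{-1}]$ in the same variables as $V$, and define $g_i$ and $f$ by the same formulas. Put
\[
R_0=\widetilde V[a,w]/(2-f)\quad\text{and}\quad J=\rr R_0+(a,x,y,x',y')R_0.
\]
The functors $H^i_\rr$, $H^i_{(a)}$ and $H^i_{(x,y,x',y')}$ vanish for $i>4$. So $H^{12}_J$ is the composite of the three right exact functors with $i=4$. Since $2E=0$, we obtain
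\[
M=H^{12}_J(R_0)\cong E\otimes_{\F_2}(H\otimes_VW).
\]
This is a non-zero $K$-vector space. It is $\bb$-torsion for $\bb=(2,a,g_1,\ldots,g_4)$.

Let $\q$ be a prime of $\widetilde V[a,w]$ containing $\bb$. In the local ring at $\q$ we have $f\in\q^2$ and $2\notin\q^2$. So $R_0$ is regular along $V(\bb)$. As its singular locus is closed, there is $u\in1+\bb R_0$ such that $R=(R_0)_u$ is regular. The element $u$ acts bijectively on $M$, so $M=H^{12}_J(R)$.

Suppose $\mu_i(P,M)>0$. Then $2\in P$, and no element of $P$ acts bijectively on $M$. So $R/P$ is a finitely generated $\F_2$-algebra containing $\F_2[t]$. Its spectrum is therefore infinite.
\end{proof}

\begin{remark}
The ring in Proposition \ref{ramified} has finite dimension, so $c=\injdim M$ is finite. Taking $i=c$ shows that the finiteness of the fibres in Theorem \ref{main} fails for this ring. We do not know whether the weaker conclusion $\dim R/P\leq1$ holds for all regular rings.
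\end{remark}

\end{document}
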